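\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PA}{\mathrm{PA}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Lt}{\mathrm{Lt}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\Pinf}[1]{\Pi^{\mathrm{in}}_{#1}}
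\newcommand{\Sinf}[1]{\Sigma^{\mathrm{in}}_{#1}}
\newcommand{\dSinf}[1]{d\text{-}\Sigma^{\mathrm{in}}_{#1}}
\newcommand{\define}[1]{\textbf{#1}}

\title{Classifying the Substructure Lattices of Models of Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every finite lattice is the lattice of elementary submodels of a model of Peano arithmetic. More generally, the lattices arising from models of size at most $\aleph_1$ are exactly the $\aleph_1$-algebraic lattices with at most $\aleph_1$ compact elements. The corresponding statement for $\aleph_2$ is independent of ZFC, relative to a Mahlo cardinal. With no restriction on size, the interstructure lattices of models of arithmetic are exactly the algebraic lattices. The models are built from a canonical Ramsey theorem for ordered partial algebras.
\end{abstract}
\maketitle

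\section{Introduction}

Peano arithmetic ($\PA$) has definable Skolem functions. The elementary submodels of one of its models therefore behave like the subgroups of a group: every subset generates one, and together they form a complete lattice. As with groups, one would like to know how much this lattice says about the model, and what it can look like.

Recent work in Scott analysis bears on the first question. The \define{Scott complexity} of a countable structure is the least complexity of an $L_{\omega_1,\omega}$-sentence that characterizes it among countable structures. Gonzalez, \L{}e\l{}yk, Rossegger, and Szlufik~\cite{GLRS} determined which Scott complexities occur for models of $\PA$. They found that the two lowest levels for nonstandard models, $\Pinf{\omega+1}$ and $\dSinf{\omega+1}$, consist of the prime models and of the other finitely generated models, respectively. Both properties can be read off the lattice of elementary submodels. Their examples at the higher levels are built from Gaifman's minimal types~\cite{Gai}, which are also the classical tool for controlling this lattice.

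The second question is much older, and has remained open even for the models of complexity $\dSinf{\omega+1}$. It is the subject of this article.

\begin{definition}
Let $\M\preceq\N$ be models of $\PA$. The \define{interstructure lattice} $\Lt(\N/\M)$ is the set $\{\K:\M\preceq\K\preceq\N\}$, ordered by inclusion. The \define{substructure lattice} $\Lt(\N)$ is the lattice of all elementary submodels of $\N$, that is, its interstructure lattice over its prime submodel.
\end{definition}

An element $x$ of a complete lattice is \define{compact} if $x\leq\bigvee X$ always implies $x\leq\bigvee X_0$ for some finite $X_0\subseteq X$. The lattice is \define{algebraic} if every element is a join of compact elements. It is \define{$\aleph_1$-algebraic} if, in addition, there are only countably many compact elements below each compact element. The compact elements of $\Lt(\N/\M)$ are the models generated over $\M$ by a single element. Hence interstructure lattices are algebraic, and substructure lattices are $\aleph_1$-algebraic. The \define{lattice problem} asks which of these lattices actually occur. The following are the main general results that were known.

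\begin{theorem}[\cite{Mil,Sch93,Sch10}; see {\cite[Chapter 4]{KS}}]\label{thm:known}
The following are substructure lattices of models of $\PA$:
\begin{enumerate}
\item distributive $\aleph_1$-algebraic lattices;
\item congruence lattices of finite algebras;
\item algebraic lattices that have countably many compact elements and are bounded in the sense of McKenzie.
\end{enumerate}
\end{theorem}

Let $\mathbf M_n$ be the lattice with $n$ incomparable elements between a bottom and a top. The first nondistributive examples were $\mathbf M_3$, due to Paris~\cite{Par}, and the pentagon, due to Wilkie~\cite{Wil}. In their survey, Abdul-Quader and Kossak~\cite[Problem 1]{AK} single out the question whether every finite lattice is a substructure lattice as the outstanding problem of the area, and record that it is open for $\mathbf M_{16}$. According to a recent preprint~\cite{OAI}, Item (2) does not cover all finite lattices. We answer the question positively, and go on to infinite lattices.

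\begin{theorem}\label{thm:main}
Let $L$ be an $\aleph_1$-algebraic lattice. Suppose that $L$ has at most $\aleph_1$ compact elements, or that only finitely many compact elements lie below each compact element. Then every countable nonstandard $\M\models\PA$ has a cofinal elementary extension $\N$ with $\Lt(\N/\M)\cong L$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $T\neq\Th(\mathbb N)$ be a completion of $\PA$ and let $\kappa\in\{\aleph_0,\aleph_1\}$. The substructure lattices of the models of $T$ of size at most $\kappa$ are exactly the $\aleph_1$-algebraic lattices with at most $\kappa$ compact elements. In particular, they include all finite lattices.
\end{corollary}

If the smaller model may vary, no bound on the size is needed.

\begin{theorem}\label{thm:inter}
Let $T$ be any completion of $\PA$. A lattice is isomorphic to $\Lt(\N/\M)$ for some models $\M\preceq\N$ of $T$ if and only if it is algebraic.
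\end{theorem}

In view of Mills' theorem on distributive lattices, one might expect that the bound in Corollary~\ref{cor:main} can be removed as well. It cannot. Let $\LP(\kappa)$ say that every $\aleph_1$-algebraic lattice with at most $\kappa$ compact elements is the substructure lattice of a model of $\PA$.

\begin{theorem}\label{thm:indep}\leavevmode
\begin{enumerate}
\item Martin's axiom $\mathrm{MA}_\kappa$ implies $\LP(\kappa)$.
\item If $\mathrm{ZFC}$ is consistent, then so is $\mathrm{ZFC}+\mathrm{GCH}+\neg\LP(\aleph_3)$.
\item If $\mathrm{ZFC}$ with a Mahlo cardinal is consistent, then so is $\mathrm{ZFC}+\mathrm{GCH}+\neg\LP(\aleph_2)$.
\end{enumerate}
\end{theorem}

Table~\ref{table} summarizes the situation. It resembles that for initial segments of the Turing degrees, where the positive theorem of Abraham and Shore~\cite{AS} at $\aleph_1$ meets the independence result of Groszek and Slaman~\cite{GS} at $\aleph_2$.

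\begin{table}[ht]
\begin{tabular}{|l|c|l|}
\hline
$\aleph_1$-algebraic lattices & All occur as $\Lt(\N)$? & Reference\\
\hline\hline
distributive & yes & \cite{Mil}\\
finite & yes & Corollary~\ref{cor:main}\\
finite below each compact element & yes & Theorem~\ref{thm:main}\\
at most $\aleph_1$ compact elements & yes & Corollary~\ref{cor:main}\\
at most $\aleph_2$ compact elements & independent & Theorem~\ref{thm:indep}\\
\hline
\end{tabular}
\medskip
\caption{Substructure lattices of models of $\PA$. The last row is relative to a Mahlo cardinal.}
\label{table}
\end{table}

We also find the least Scott complexity of a model with a given lattice (Theorem~\ref{thm:scott}). The theory $\Th(\mathbb N)$ has to be excluded from Corollary~\ref{cor:main}, since Gaifman and Paris showed that no end extension has interstructure lattice $\mathbf M_3$ (see~\cite[Section 4]{AK}). For this theory we obtain every lattice from Theorem~\ref{thm:main} with a new bottom element adjoined (Theorem~\ref{thm:ta}), but not a full classification. We also leave open whether ZFC refutes $\LP(\kappa)$ for some large $\kappa$, and whether the Mahlo cardinal is necessary.

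The established approach to the problem, developed by Schmerl~\cite{Sch86}, is to represent a lattice by equivalence relations on a finite set in such a way that a canonical partition theorem holds. One then applies that theorem to sets of nonstandard finite size. We keep this outline. The new point is to view $L$ as the lattice of \emph{subalgebras} of a partial algebra $D$. The underlying set of the representation consists of the embeddings of $D$ into a large finite partial algebra, and a subalgebra $U$ is represented by the relation of agreeing on $U$. A Ramsey theorem of Hubi\v cka and Ne\v set\v ril~\cite{HN} lets us prove that these are the only canonical relations. Structural Ramsey theory for relational structures was brought to models of $\PA$ by Abramson and Harrington~\cite{AH}, and Schmerl~\cite{Sch02} used it to prescribe automorphism groups. Our construction belongs to the same family.

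Section~\ref{sec:algebras} proves the canonical Ramsey theorem and finds suitable partial algebras for our lattices. Section~\ref{sec:models} turns these algebras into models of $\PA$ and derives all the positive results. Section~\ref{sec:missing} constructs, in forcing extensions, lattices that no model realizes.

\section{Ordered partial algebras}\label{sec:algebras}

A \define{vocabulary} $\tau$ is a set of function symbols of positive arity. Throughout, a \define{$\tau$-algebra} is a linearly ordered set, possibly empty, with a \emph{partial} operation for each symbol of $\tau$. No compatibility between the order and the operations is required.

A subset of an algebra $A$ is \define{closed} if it contains every defined value of an operation at arguments from the subset. With the induced structure it is then a \define{subalgebra}. We write $\gen X$ for the least closed set containing $X$, and $\Sub(A)$ for the lattice of closed sets. An \define{embedding} is an isomorphism, respecting the order, onto a subalgebra. In particular, the range of an embedding is closed. The set of embeddings of $D$ into $B$ is $\Emb(D,B)$.

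Suppose that $B_1,\dots,B_r$ have a common subalgebra $Z$, and that any two of them intersect in $Z$. A \define{free amalgam} of them over $Z$ is an algebra on $\bigcup_iB_i$ whose operations are the unions of those of the $B_i$, and whose order extends their orders. Free amalgams exist, and they contain each $B_i$ as a subalgebra.

We will use the following theorem. It is~\cite[Theorem 1.3]{EHN}, applied to the free amalgamation class of all finite sets with partial operations; see also~\cite[Theorem 2.19]{HN}.

\begin{theorem}[\cite{HN,EHN}]\label{thm:ramsey}
Let $\tau$ be finite, let $D$ and $B$ be finite $\tau$-algebras, and let $r\geq1$. There is a finite $\tau$-algebra $C$ such that, for every $r$-coloring of $\Emb(D,C)$, there is $g\in\Emb(B,C)$ for which all the maps $ge$ with $e\in\Emb(D,B)$ have the same color.
\end{theorem}

By applying the theorem repeatedly, we can treat finitely many algebras $D$, each with its own coloring, at once.

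\subsection{A canonical Ramsey theorem}
Fix a finite vocabulary $\tau$. The finite $\tau$-algebras form an amalgamation class. Let $F$ be its Fra\"iss\'e limit. Thus $F$ is the union of a chain $F_0\subseteq F_1\subseteq\cdots$ of finite subalgebras. Every embedding into $F$ of a subalgebra of a finite algebra $B$ extends to $B$, and every isomorphism between finite subalgebras of $F$ extends to an automorphism. Let $G$ be the automorphism group of $F$, and let $G_X$ be the pointwise stabilizer of $X$.

The next lemma verifies a standard criterion for weak elimination of imaginaries. See~\cite[Section 5.1]{BJJ} for a related argument with ordered Fra\"iss\'e classes.

\begin{lemma}\label{lem:stab}
If $X,Y\subseteq F$ are finite and closed, then $G_X\cup G_Y$ generates $G_{X\cap Y}$.
\end{lemma}

\begin{proof}
Let $Z=X\cap Y$, and let $K\leq G_Z$ be the group generated by $G_X\cup G_Y$. Let $\Omega=\{g\res X:g\in G_Z\}$, the set of embeddings of $X$ into $F$ that fix $Z$ pointwise. Since $G_X\leq K$, we can define a $G_Z$-invariant equivalence relation on $\Omega$ by
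\[g\res X\approx g'\res X\iff gK=g'K.\]
We have to show that it has just one class.

Let $p,p'$ be strictly increasing maps from $X$ into a linear ordering that agree on $Z$. Call $p'$ a \define{shift} of $p$ if
\[p(x)<p'(x)\ \text{ for } x\in X\setminus Z,\qquad p'(x)<p(y)\ \text{ for } x<y \text{ in } X.\]
These conditions imply that the two ranges meet in $p(Z)$, and they determine the order on the union of the ranges. Call $(e,e')\in\Omega^2$ a \define{step} if $e'$ is a shift of $e$, and $e(X)\cup e'(X)$ is closed in $F$ and is a free amalgam of $e(X)$ and $e'(X)$ over $Z$. By homogeneity, $G_Z$ acts transitively on the steps.

\begin{claim}
If $(e,e')$ is a step, then $e\approx e'$.
\end{claim}

\begin{proof}
It is enough to check this for one step. Let $W=\gen{X\cup Y}$, and let $w\mapsto w'$ be an isomorphism over $Y$ onto a copy $W'$ with $W\cap W'=Y$. Form the free amalgam of $W$ and $W'$ over $Y$ in which $w'$ immediately follows $w$ for every $w\in W\setminus Y$. Embed it in $F$ over $W$. Then $w\mapsto w'$ extends to some $g\in G_Y$, so $\mathrm{id}_X\approx g\res X$. By the choice of the order, $g\res X$ is a shift of $\mathrm{id}_X$. The set $X\cup g(X)$ meets $W$ in $X$ and $W'$ in $g(X)$. Hence it is closed and is a free amalgam over $Z$, and $(\mathrm{id}_X,g\res X)$ is a step.
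\end{proof}

Now let $e,e'\in\Omega$ be arbitrary. Let $V=\gen{e(X)\cup e'(X)}$, and identify $V$, as an ordered set, with a set of real numbers. Choose $\varepsilon>0$ so that distinct points of $V$ are more than $3\varepsilon$ apart. For $i\leq m$ put
\[p_i=(1-i/m)e+(i/m)e'\colon X\to\mathbb R,\]
where $m\geq1$ is so large that $|p_{i+1}(x)-p_i(x)|<\varepsilon$ for all $i<m$ and $x\in X$. Each $p_i$ fixes $Z$, and $p_i(y)-p_i(x)>3\varepsilon$ whenever $x<y$. For $i<m$, let $q_i$ be $p_i$ on $Z$ and $p_i+\varepsilon$ on $X\setminus Z$. Then $q_i$ is a shift of both $p_i$ and $p_{i+1}$.

All the inequalities involved are strict. We may therefore perturb the values of $p_1,\dots,p_{m-1},q_0,\dots,q_{m-1}$ on $X\setminus Z$ so that they are pairwise distinct and lie outside $V$. Use each of these maps to copy the operations of $X$ to its range. Take the free amalgam of these copies and $V$ over $Z$, ordered as in $\mathbb R$, and embed it in $F$ over $V$. All the pairs $(p_i,q_i)$ and $(p_{i+1},q_i)$ become steps. Thus $e=p_0\approx p_m=e'$.
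\end{proof}

\begin{lemma}\label{lem:invariant}
Let $D$ be a finite $\tau$-algebra and let $\sim$ be a $G$-invariant equivalence relation on $\Emb(D,F)$. There is a closed $U\subseteq D$ such that $e\sim e'$ if and only if $e\res U=e'\res U$.
\end{lemma}

\begin{proof}
We may assume that $D$ is a subalgebra of $F$. Let $H\leq G$ be the stabilizer of the class of $\mathrm{id}_D$. Then $G_D\leq H$, and $g\res D\sim g'\res D$ if and only if $gH=g'H$. By Lemma~\ref{lem:stab} there is a least finite closed set $U$ with $G_U\leq H$, and $U\subseteq D$. If $h\in H$, then $G_{h(U)}=hG_Uh^{-1}\leq H$, so $U\subseteq h(U)$. As $U$ is finite and $h$ preserves the order, $h$ fixes $U$ pointwise. Hence $H=G_U$.
\end{proof}

\begin{definition}\label{def:canonical}
Let $B$ be a $\tau$-algebra. A function $t$ whose domain includes $B^m$ is \define{canonical on $B$} if the following hold.
\begin{enumerate}
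\item[(C1)] For every finite $\tau$-algebra $D$ and every $\bar d\in D^m$, there is a closed $U\subseteq D$ such that for all $e,e'\in\Emb(D,B)$,
\[t(e\bar d)=t(e'\bar d)\iff e\res U=e'\res U.\]
\item[(C2)] If $\bar b\in B^m$ and $t(\bar b)\in B$, then $t(\bar b)\in\gen{\bar b}$.
\end{enumerate}
\end{definition}

When $\tau$ is empty, (C1) is the conclusion of the canonical Ramsey theorem of Erd\H os and Rado~\cite{ER}. Condition (C2) is needed only for Theorem~\ref{thm:scott}.

\begin{theorem}\label{thm:canonical}
For every finite $\tau$-algebra $B$ and every $m\in\omega$ there is a finite $\tau$-algebra $C$ such that every function on $C^m$ is canonical on some subalgebra of $C$ isomorphic to $B$.
\end{theorem}

\begin{proof}
Condition (C1) is vacuous if $|D|>|B|$. So there are finitely many requirements: (C2), and (C1) for finitely many pairs $(D,\bar d)$. Each requirement is inherited by subalgebras. It therefore suffices to prove the theorem for one requirement at a time and for all $B$, and then to iterate.

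Fix $(D,\bar d)$ and $B$, and suppose that no $C$ works for this instance of (C1). For each $n$ we apply Theorem~\ref{thm:ramsey}, with target $F_n$, to one coloring for each pair $e,e'\in\Emb(D,F_n)$. This coloring records, of an embedding $h$ of $\gen{e(D)\cup e'(D)}$, whether $t(he\bar d)=t(he'\bar d)$. We obtain a finite algebra $C_n$ that does not depend on $t$. Let $t_n$ be a function on $C_n^m$ witnessing that $C_n$ does not work, and let $g_n\in\Emb(F_n,C_n)$ be homogeneous for the resulting colorings. Define an equivalence relation on $\Emb(D,F_n)$ by
\[e\sim_ne'\iff t_n(g_ne\bar d)=t_n(g_ne'\bar d).\]
If $\sigma\in G$ and $e,e',\sigma e,\sigma e'$ all map into $F_n$, then by homogeneity $e\sim_ne'$ if and only if $\sigma e\sim_n\sigma e'$. Hence the limit $\sim$ of the relations $\sim_n$ along a nonprincipal ultrafilter is a $G$-invariant equivalence relation on $\Emb(D,F)$. By Lemma~\ref{lem:invariant}, it is the relation of agreeing on some closed $U$. Regard $B$ as a subalgebra of $F$. For some $n$ we have $B\subseteq F_n$, and $\sim_n$ agrees with $\sim$ on the finite set $\Emb(D,B)$. Then $t_n$ meets the requirement on $g_n(B)$, a contradiction.

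For (C2), use successive free amalgams to extend $B$ to a finite algebra $B^+$ such that for each closed $U\subseteq B$, some $e_U\in\Emb(B,B^+)$ has exactly $U$ as its set of fixed points. Take $C$ from Theorem~\ref{thm:ramsey} for $B$, $B^+$ and $2^{|B|^{m+1}}$ colors. Given $t$, color $h\in\Emb(B,C)$ by the set $\{(\bar b,b)\in B^{m+1}:t(h\bar b)=hb\}$, and let $g\in\Emb(B^+,C)$ be homogeneous. Suppose that $\bar b,b$ come from $B$ and $t(g\bar b)=gb$. For $U=\gen{\bar b}$ we get
\[ge_Ub=t(ge_U\bar b)=t(g\bar b)=gb,\]
so $b\in U$. Thus (C2) holds on $g(B)$.
\end{proof}

\subsection{Algebras with a prescribed lattice}
To apply a theorem about finite algebras to an infinite one, we need finite approximations that are closed. For a vocabulary $\tau=\{f_0,f_1,\dots\}$, let $\tau_k=\{f_i:i<k\}$, and let $\gen X_k$ be the closure of $X$ under the operations in $\tau_k$.

\begin{definition}
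An algebra in the vocabulary $\{f_0,f_1,\dots\}$ is \define{stratified} if $\gen X_k$ is finite for every finite $X$ and every $k\in\omega$.
\end{definition}

The full closure $\gen X=\bigcup_k\gen X_k$ may still be infinite.

\begin{proposition}\label{prop:stratified}
Let $L$ be an $\aleph_1$-algebraic lattice and let $S$ be its set of nonzero compact elements. In each of the following cases there is a stratified algebra $A$ with universe $S$ such that $\Sub(A)\cong L$:
\begin{enumerate}
\item every element of $S$ has finitely many predecessors in $S$;
\item $|S|\leq\aleph_1$;
\item $|S|\leq\kappa$ and $\mathrm{MA}_\kappa$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
A \define{rule} is a triple $(x,y,z)\in S^3$ with $z\leq x\vee y$. A set \define{obeys} this rule if it contains $z$ whenever it contains $x$ and $y$. Let $\Gamma$ be the set of rules. The subsets of $S$ that obey all rules are the ideals of the semilattice of compact elements, with $0$ removed. Since $L$ is algebraic, they form a lattice isomorphic to $L$. Since $L$ is $\aleph_1$-algebraic, every countable subset of $S$ lies in a countable set that obeys all rules.

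Given $\rho\colon\Gamma\to\omega$, call a set \define{$k$-closed} if it obeys every rule $\gamma$ with $\rho(\gamma)\leq k$. It suffices to find $\rho$ such that
\begin{equation}\label{eq:grading}
\text{for all $k$, every finite subset of $S$ lies in a finite $k$-closed set.}
\end{equation}
Indeed, for $x,y\in S$ let $(h_n(x,y))_{n\in\omega}$ list the elements of $S$ below $x\vee y$, with repetitions allowed. Put $f_{j,n}(x,y)=h_n(x,y)$ if $\rho(x,y,h_n(x,y))=j$, and leave it undefined otherwise. Let $A$ be $S$ with these countably many operations and any linear order. Its closed sets are the sets that obey all rules. A $k$-closed set is closed under all $f_{j,n}$ with $j\leq k$, so $A$ is stratified by~\eqref{eq:grading}.

In case (1), the constant function $\rho=0$ works.

In case (2), write $S$ as an increasing union of countable sets $S_\alpha$, $\alpha<\omega_1$, that obey all rules. Fix injections $i_\alpha\colon S_\alpha\to\omega$. For a rule $(x,y,z)$, let $\alpha$ be least with $x,y\in S_\alpha$, and put $\rho(x,y,z)=i_\alpha(z)$. Fix $k$. We show by induction on $\alpha$ that each finite $X\subseteq S_\alpha$ lies in a finite $k$-closed subset of $S_\alpha$. Let
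\[X'=X\cup\{z\in S_\alpha:i_\alpha(z)\leq k\},\qquad S_{<\alpha}=\bigcup_{\beta<\alpha}S_\beta.\]
By induction, $X'\cap S_{<\alpha}$ lies in a finite $k$-closed set $Y\subseteq S_{<\alpha}$. Consider a rule $(x,y,z)$ with $x,y\in X'\cup Y$ and $\rho(x,y,z)\leq k$. If $x,y\in S_{<\alpha}$, then $x,y\in Y$ and so $z\in Y$. Otherwise $i_\alpha(z)\leq k$ and so $z\in X'$. Thus $X'\cup Y$ is $k$-closed.

In case (3), consider the triples $(X,k,r)$ where $X\subseteq S$ is finite, $k\in\omega$, and $r\colon\Gamma\cap X^3\to\omega$. Let $(X',k',r')$ extend $(X,k,r)$ if $X'\supseteq X$, $k'\geq k$, $r'\supseteq r$, and
\[r'(x,y,z)>k\quad\text{for all rules with $x,y\in X$ and $z\in X'\setminus X$}.\]
This is a partial order. For each finite $X_0$ and each $k_0$, the conditions with $X\supseteq X_0$ and $k\geq k_0$ are dense, because new rules can be given large values. If a filter meets all these dense sets, then the union $\rho$ of its third coordinates is defined on all of $\Gamma$, and $X$ is $k$-closed for every $(X,k,r)$ in the filter. This gives~\eqref{eq:grading}.

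It remains to check the countable chain condition. Given uncountably many conditions, we may assume that their sets $X$ form a $\Delta$-system with root $R$, and that they share $k$ and $r\res R^3$. Let $R^+\supseteq R$ be a countable set that obeys all rules. After discarding countably many conditions, we have $X\cap R^+=R$ for each of them. Take two of these conditions, $(X,k,r)$ and $(X',k,r')$. Extend $r\cup r'$ to $\Gamma\cap(X\cup X')^3$ by giving every new rule the value $k+1$. A rule with $x,y\in X$ and $z\in X'\setminus X$ is new, since otherwise $x,y\in R$ and so $z\in X'\cap R^+=R$. The same holds with $X$ and $X'$ exchanged. So we have found a common extension.
\end{proof}

\section{From ordered partial algebras to models of $\PA$}\label{sec:models}

For $\M\preceq\N$ and $X\subseteq N$, we write $\M(X)$ for the Skolem closure of $M\cup X$ in $\N$. The goal of this section is the following theorem, which has no restriction on the size of $A$.

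\begin{theorem}\label{thm:transfer}
Let $\M\models\PA$ be countable and nonstandard, and let $A$ be a stratified algebra. There are a cofinal elementary extension $\N$ of $\M$ and an injection $a\mapsto a^*$ of $A$ into $N$ such that $X\mapsto\M(X^*)$ is an isomorphism from $\Sub(A)$ onto $\Lt(\N/\M)$. Moreover, every nonstandard element of $\N$ is greater than some nonstandard element of $\M$.
\end{theorem}

\subsection{Algebras coded in a model}
Fix $\M$ as in the theorem and a vocabulary $\tau=\{f_0,f_1,\dots\}$. Let $t_0,t_1,\dots$ list all total functions, of all finite arities including $0$, that are definable in $\M$ with parameters. Since $\tau_k$ is finite, we can speak inside $\M$ about coded, that is $\M$-finite, $\tau_k$-algebras. Definition~\ref{def:canonical} then becomes a first-order statement, whose quantifiers range over coded algebras, sets and maps.

\begin{lemma}\label{lem:sequence}
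There are $\tau_k$-algebras $\B_k$ coded in $\M$ and nonstandard elements $n_k\in M$, for $k\in\omega$, such that:
\begin{enumerate}
\item[(a)] every finite $\tau_k$-algebra embeds in $\B_k$;
\item[(b)] the $\tau_k$-reduct of $\B_{k+1}$ is a subalgebra of $\B_k$;
\item[(c)] $\M$ satisfies that $t_k$ is canonical on $\B_{k+1}$;
\item[(d)] for every finite $\tau_{k+1}$-algebra $D$ and tuple $\bar d$ from $D$ of the arity of $t_k$, the value $\min(t_k(e\bar d),n_k)$ is the same for all $e\in\Emb(D,\B_{k+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\B_0$ be a bounded interval of $\M$ of nonstandard length. Given $\B_k$, let $\theta(n)$ be a formula, with parameters, saying that there is a coded $\tau_{k+1}$-algebra $B'$ such that
\begin{itemize}
\item every $\tau_{k+1}$-algebra with at most $n$ elements embeds in $B'$,
\item the $\tau_k$-reduct of $B'$ is a subalgebra of $\B_k$,
\item $t_k$ is canonical on $B'$, and
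\item for all $D$ and $\bar d$, the value $\min(t_k(e\bar d),n)$ is the same for all $e\in\Emb(D,B')$.
\end{itemize}

We show that $\M\models\theta(n)$ for standard $n$, arguing outside $\M$. Let $B$ be a finite $\tau_{k+1}$-algebra in which all those with at most $n$ elements embed. Obtain $B^+$ by applying Theorem~\ref{thm:ramsey} with target $B$ and $n+1$ colors, once for each pair $(D,\bar d)$ with $|D|\leq|B|$. Let $C$ be given by Theorem~\ref{thm:canonical} for $B^+$ and the arity of $t_k$. By (a), we may assume that the $\tau_k$-reduct of $C$ is a subalgebra of $\B_k$. In particular $C\subseteq M$, so $t_k$ is defined on tuples from $C$. It is canonical on a copy of $B^+$ in $C$. Inside this copy there is a copy $B'$ of $B$ that is homogeneous for all the colorings $e\mapsto\min(t_k(e\bar d),n)$. Thus $B'$ has all four properties. As $B'$ is finite, it is coded in $\M$, and $\M$ evaluates these properties correctly.

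By overspill, $\M\models\theta(n_k)$ for some nonstandard $n_k$. Let $\B_{k+1}$ be a witness.
\end{proof}

Note that Theorem~\ref{thm:ramsey} was applied only to standard finite algebras. We do not need its provability in $\PA$.

\subsection{Constructing the extension}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Take $\B_k$ and $n_k$ from Lemma~\ref{lem:sequence} for the vocabulary of $A$. Let $I$ be the set of pairs $(X,l)$ with $X\subseteq A$ finite and $l\in\omega$. Choose an ultrafilter on $I$ that contains all the sets $\{(X',l'):X'\supseteq X,\ l'\geq l\}$. Since $A$ is stratified, (a) provides embeddings of $\tau_l$-algebras
\[e_{X,l}\colon\gen X_l\to\B_l.\]
For $a\in A$, the map $(X,l)\mapsto e_{X,l}(a)$ is defined almost everywhere. Let $a^*$ be the element that it represents in the ultrapower of $\M$. Let $\N=\M(A^*)$, computed in this ultrapower. Every element of $\N$ has the form $t_k(\bar a^*)$. Since $t_k$ is bounded in $\M$ on tuples from $\B_0$, the extension is cofinal.

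Write $\B_k^{\N}$ for the algebra that the code of $\B_k$ defines in $\N$. For a fixed finite algebra $D$, being an embedding of $D$ into $\B_k$ is a first-order property of the tuple of values. If $D$ is a finite subalgebra of the $\tau_k$-reduct of $A$, then by (b) the map $e_{X,l}\res D$ has this property whenever $X\supseteq D$ and $l\geq k$. By \L o\'s's theorem,
\begin{equation}\label{eq:embedding}
a\mapsto a^*\text{ embeds the $\tau_k$-algebra $\gen X_k$ in $\B_k^{\N}$, for all finite $X\subseteq A$.}
\end{equation}
In particular, $a\mapsto a^*$ is injective.

\begin{claim}\label{claim:closure}
For $X\subseteq A$ and $b\in A$, we have $b^*\in\M(X^*)$ if and only if $b\in\gen X$.
\end{claim}

\begin{proof}
If $b=f_i(\bar a)$, then by~\eqref{eq:embedding} the operation $f_i$ of $\B_{i+1}^{\N}$ sends $\bar a^*$ to $b^*$. This operation is definable over $M$, which proves the implication from right to left.

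Conversely, suppose that $b^*=t(\bar a^*)$, where $\bar a$ is from $X$ and $t$ is definable over $M$. Let $k$ be such that $t_k(\bar x,y)$ is $1$ if $t(\bar x)=y$ and $0$ otherwise. Let $D=\gen{\bar ab}_{k+1}$, and let $U\subseteq D$ be given by (c) and (C1) for the tuple $\bar ab$. By (a), $\B_{k+1}$ contains three pairwise disjoint copies of $D$. Since $t_k$ takes only two values, $U$ is empty. Thus $t_k(e\bar a,eb)$ is constant for $e\in\Emb(D,\B_{k+1})$. By elementarity and~\eqref{eq:embedding}, the constant is $1$. In other words, $t(e\bar a)=eb$ for all such $e$.

By (a) again, a free amalgam of two copies of $D$ over $\gen{\bar a}_{k+1}$ embeds in $\B_{k+1}$. This gives $e,e'\in\Emb(D,\B_{k+1})$ that agree exactly on $\gen{\bar a}_{k+1}$. Then $eb=t(e\bar a)=t(e'\bar a)=e'b$, so $b\in\gen{\bar a}_{k+1}$.
\end{proof}

\begin{claim}\label{claim:generators}
For every $c\in N$ there is a finite $U\subseteq A$ with $\M(c)=\M(U^*)$.
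\end{claim}

\begin{proof}
Write $c=t_k(\bar a^*)$. Let $D=\gen{\bar a}_{k+1}$, and let $U\subseteq D$ be given by (c) and (C1) for $\bar a$. By elementarity, the equivalence in (C1) also holds for embeddings of $D$ into $\B_{k+1}^{\N}$. By~\eqref{eq:embedding}, $a\mapsto a^*$ is one of these. Hence, for every $e\in\Emb(D,\B_{k+1}^{\N})$,
\[t_k(e\bar a)=c\iff e(u)=u^*\text{ for all }u\in U.\]
So $c$ is the unique value of $t_k(e\bar a)$ for an embedding $e$ satisfying the right side. Likewise, each $u^*$ is the unique value of $e(u)$ for an embedding $e$ satisfying the left side. These are first-order definitions over $M\cup U^*$ and over $M\cup\{c\}$, respectively.
\end{proof}

By Claim~\ref{claim:closure}, closed sets $X,Y$ satisfy $X\subseteq Y$ if and only if $\M(X^*)\subseteq\M(Y^*)$. Given $\K\in\Lt(\N/\M)$, the set $X=\{a:a^*\in K\}$ is closed by Claim~\ref{claim:closure}, and $\K=\M(X^*)$ by Claim~\ref{claim:generators}. So our map is an isomorphism.

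Finally, let $c=t_k(\bar a^*)$. By (d), elementarity and~\eqref{eq:embedding}, we have $\min(c,n_k)\in M$. Thus $c\in M$ or $c\geq n_k$, which gives the last assertion of the theorem.
\end{proof}

\subsection{Using the extension for the lattice problem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Corollary~\ref{cor:main} and Theorem~\ref{thm:indep}(1)]
In each case Proposition~\ref{prop:stratified} gives a stratified algebra $A$ with $\Sub(A)\cong L$. Theorem~\ref{thm:transfer} then gives $\N$ with $\Lt(\N/\M)\cong L$ and $|N|=|A|+\aleph_0$. If $T\neq\Th(\mathbb N)$, then the prime model of $T$ is nonstandard. Taking it as $\M$, we get $\Lt(\N)\cong L$. Conversely, the substructure lattice of a model of size at most $\kappa$ is $\aleph_1$-algebraic and has at most $\kappa$ compact elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inter}]
We noted in the introduction that interstructure lattices are algebraic. Let $L$ be algebraic, and define $S$ and the set $\Gamma$ of rules as in Proposition~\ref{prop:stratified}. Let $A$ be the disjoint union of $S$ and $\Gamma$, ordered arbitrarily. Give it a ternary partial operation with $f_0(\gamma,x,y)=z$ exactly when $\gamma=(x,y,z)\in\Gamma$, and let $f_1,f_2,\dots$ be nowhere defined. Closing a set adds no rules, and it adds at most one element of $S$ for each rule in the set. So $A$ is stratified.

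The set $\Gamma$ is closed in $A$, and its closed supersets are the sets $\Gamma\cup X$ where $X\subseteq S$ obeys all rules. These form a lattice isomorphic to $L$. Apply Theorem~\ref{thm:transfer} to $A$ and a countable nonstandard $\M_0\models T$, and put $\M=\M_0(\Gamma^*)$. Then $\Lt(\N/\M)\cong L$.
\end{proof}

We turn to true arithmetic. Let $1\oplus L$ be $L$ with a new least element. We use Blass' theorem~\cite{Bla} that two finitely generated cofinal elementary submodels of a model of $\PA$ have a cofinal intersection (see~\cite[Section 2.2]{AK}).

\begin{theorem}\label{thm:ta}
If $L$ is as in Theorem~\ref{thm:main}, then there is $\N\models\Th(\mathbb N)$ with $\Lt(\N)\cong1\oplus L$. In particular, every finite lattice with a unique atom is the substructure lattice of a model of $\Th(\mathbb N)$.
\end{theorem}

\begin{proof}
Let $\M$ be a minimal elementary extension of $\mathbb N$~\cite{Gai}, so that each nonstandard element of $\M$ generates $\M$. Take $\N$ from Theorem~\ref{thm:transfer} with $\Lt(\N/\M)\cong L$. It suffices to show that $\M\subseteq\mathbb N(c)$ for every nonstandard $c\in N$. There is a nonstandard $b\in M$ with $b<c$. Every element of $\M$ is $t(b)$ for a Skolem term $t$, and $t(b)\leq\max_{x\leq c}t(x)\in\mathbb N(c)$. As $\M$ is cofinal in $\N$, so is $\mathbb N(c)$. By Blass' theorem, $\mathbb N(c)\cap\M$ is nonstandard, and hence equals $\M$.
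\end{proof}

\subsection{Lattices and Scott complexity}
The results of~\cite{GLRS} give a lower bound on the Scott complexity of a model in terms of its lattice. We can now show that this bound is attained for every lattice.

\begin{theorem}\label{thm:scott}
Let $T\neq\Th(\mathbb N)$ be a completion of $\PA$. Let $L$ be an algebraic lattice with more than one element and with countably many compact elements. The least Scott complexity of a model $\N\models T$ with $\Lt(\N)\cong L$ is $\dSinf{\omega+1}$ if the top of $L$ is compact, and $\Pinf{\omega+2}$ otherwise.
\end{theorem}

\begin{proof}
Such models exist by Corollary~\ref{cor:main}. They are countable and not prime, and they are finitely generated exactly when the top of $L$ is compact. By~\cite[Section 4]{GLRS}, a finitely generated model that is not prime has Scott complexity $\dSinf{\omega+1}$, and a countable model that is not finitely generated has no $\Sinf{\omega+2}$ Scott sentence. So it remains to find one such model with a $\Pinf{\omega+2}$ Scott sentence.

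Let $\M$ be the prime model of $T$, and let $A$ be a countable stratified algebra with $\Sub(A)\cong L$. For each $a\in A$, add to $A$ the identity map on $\{a\}$ as a partial operation $\iota_a$. This changes no closures. Build $\N$ as in Theorem~\ref{thm:transfer}. We show that distinct elements of $\N$ have distinct types. Note that all parameters from $M$ are definable.

First suppose that $c$ has the same type as some $a^*$. Write $c=t_k(\bar b^*)$. Since $a^*$ belongs to $\B_{k+1}^{\N}$, so does $c$. By~\eqref{eq:embedding}, $(\gen{\bar b}_{k+1})^*$ is a finite closed subset of $\B_{k+1}^{\N}$, so it contains $c$ by (C2). Thus $c=b^*$ for some $b\in A$. For large $l$, the operation $\iota_a$ of $\B_l^{\N}$ is defined at $a^*$, and hence at $b^*$. By~\eqref{eq:embedding}, it is defined at $b$ in $A$. So $b=a$ and $c=a^*$.

Now suppose that $c$ and $c'$ are any two elements of the same type. By Claim~\ref{claim:generators}, there are a tuple $\bar u$ from $A$ and definable maps $s,s'$ with $s(c)=\bar u^*$ and $s'(s(c))=c$. The previous paragraph, applied to each coordinate, gives $s(c')=\bar u^*$. Hence $c'=s'(s(c'))=c$.

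The automorphism orbit of each tuple of $\N$ is therefore defined by the conjunction of its type, which is a $\Pinf{\omega}$ formula. By Montalb\'an~\cite{Mon}, a countable structure whose orbits are all $\Sinf{\alpha}$-definable has a $\Pinf{\alpha+1}$ Scott sentence. We apply this with $\alpha=\omega+1$.
\end{proof}

\section{Missing lattices for models of $\PA$}\label{sec:missing}

In a stratified algebra, finitely many operations never generate an infinite set from a finite one. This is more than a convenience of the proof. If a model of $\PA$ generates an infinite sequence by iterating a fixed Skolem term, then it codes the sequence, and the code generates a submodel that must fit somewhere in the lattice. In this section we construct lattices that force such an iteration and have no room for the code.

\subsection{An obstruction}

\begin{definition}
A family $\G$ of partial functions from a set $Z$ to itself is \define{tangled} if, for every choice of colorings $c_g\colon\dom g\to\omega$ for $g\in\G$, there are $g,h\in\G$ and pairwise distinct $z_0,z_1,\ldots\in Z$ such that
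\[g(z_{2n})=z_{2n+1}\quad\text{and}\quad h(z_{2n+1})=z_{2n+2}\quad\text{for all }n,\]
and neither $c_g(z_{2n})$ nor $c_h(z_{2n+1})$ depends on $n$.
\end{definition}

The lattice in the next proof is modeled on exact pairs in the Turing degrees.

\begin{proposition}\label{prop:obstruction}
Suppose that $\G$ is a tangled family on $Z$ with $|Z|,|\G|\leq\kappa$. Then there is an $\aleph_1$-algebraic lattice $L$ with at most $\kappa$ compact elements that is not isomorphic to any $\Lt(\N/\M)$ with $\M$ countable. In particular, $\LP(\kappa)$ fails.
\end{proposition}

\begin{proof}
Let $P$ be the disjoint union of $Z$, $\G$ and $\{a_0,a_1\}$. Take two disjoint copies $P^0,P^1$ of $P$, and write $u^j$ for the copy of $u$ in $P^j$. Call $X\subseteq P^0\cup P^1$ closed if, for all $i,j<2$, $g\in\G$ and $z\in\dom g$,
\[a_i^j,\ g^j,\ z^j\in X\implies g(z)^j\in X.\]
Let $L$ be the lattice of closed sets. Its compact elements are the closures of finite sets, and these closures are countable. So $L$ is $\aleph_1$-algebraic and has at most $\kappa$ compact elements.

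Suppose that $\Phi\colon L\to\Lt(\N/\M)$ is an isomorphism and that $\M$ is countable. Each singleton $\{u\}$ is closed and compact, so $\Phi(\{u\})=\M([u])$ for some element $[u]\in N$. For closed $X$, it follows that $\Phi(X)$ is generated over $\M$ by $\{[u]:u\in X\}$, and that $[u]\in\Phi(X)$ if and only if $u\in X$.

Let $g\in\G$ and $z\in\dom g$. Since $\Phi$ preserves joins, there are total functions $t_{ij}$, definable over $M$, such that
\[[g(z)^j]=t_{ij}([a_i^j],[g^j],[z^j])\qquad(i,j<2).\]
Let $c_g(z)$ be such a quadruple of functions. There are only countably many possible values. As $\G$ is tangled, we obtain $g$, $h$ and $(z_n)_{n\in\omega}$, with one quadruple $(t_{ij})$ serving at all even steps and one quadruple $(t'_{ij})$ at all odd steps. By recursion inside $\N$, define $s_{ij}\colon N\to N$ by $s_{ij}(0)=[z_0^j]$ and
\[s_{ij}(n+1)=\begin{cases}t_{ij}([a_i^j],[g^j],s_{ij}(n))&\text{if $n$ is even,}\\ t'_{ij}([a_i^j],[h^j],s_{ij}(n))&\text{if $n$ is odd.}\end{cases}\]
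This function is definable over $M$ from $[a_i^j],[g^j],[h^j],[z_0^j]$. For standard $n$ we have $s_{ij}(n)=[z_n^j]$.

The model $\Phi(P^j)$ contains the parameters of $s_{0j}$ and $s_{1j}$, and it is nonstandard because it properly extends $\M$. By overspill, there is a nonstandard $\nu_j\in\Phi(P^j)$ such that $s_{0j}$ and $s_{1j}$ agree below $\nu_j$. By symmetry we may assume that $\nu_1\leq\nu_0$. Let $w$ be the least code of the sequence
\[(s_{00}(n))_{n<\nu_1}=(s_{10}(n))_{n<\nu_1}.\]
The sets $X_i=(P^0\cup P^1)\setminus\{a^0_{1-i}\}$ are closed, and the two descriptions of $w$ show that
\[w\in\Phi(X_0)\cap\Phi(X_1)=\Phi(X_0\cap X_1).\]
Hence $w$ is definable over $M$ from elements $[u]$ with $u\in Y\cup P^1$, for some finite $Y\subseteq P^0\setminus\{a_0^0,a_1^0\}$. The set $Y\cup P^1$ is closed, so $w\in\Phi(Y\cup P^1)$. But each $[z_n^0]$ is definable from $w$. Therefore all the elements $z_n^0$ belong to the finite set $Y$, a contradiction.

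The last assertion follows because prime models are countable.
\end{proof}

\subsection{Forcing a tangled family}
Let $\Q$ be a forcing and let $\lambda$ be a cardinal. A $\Q$-name $\dot g$ for a function from $\lambda$ to $\lambda$ is \define{free} if for every $q\in\Q$ there is $\gamma<\lambda$ such that, whenever $\gamma\leq\alpha<\lambda$ and $\beta<\lambda$, some extension of $q$ forces $\dot g(\alpha)=\beta$. The next lemma adapts the proof of the Erd\H os--Rado partition theorem by elementary submodels. The forcing in it is allowed to collapse $\lambda$.

\begin{lemma}\label{lem:path}
Assume $\mathrm{CH}$ and let $\lambda=\omega_2$. Let $\Q$ be $\sigma$-closed, let $\dot g$ be a free name, and suppose that $q_0\Vdash\dot c\colon\lambda\to\omega$. There are $k\in\omega$, ordinals $\alpha_0<\alpha_1<\cdots$ below $\lambda$, and conditions $p_0,p_1\leq q_0$ such that for $i<2$ and all $n\equiv i\pmod 2$,
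\[p_i\Vdash\dot g(\alpha_n)=\alpha_{n+1}\wedge\dot c(\alpha_n)=k.\]
\end{lemma}

\begin{proof}
Let $H$ be an elementary submodel of a sufficiently large $H(\theta)$ that has size $\aleph_1$, is closed under $\omega$-sequences, and contains $\Q,\dot g,\dot c,q_0$. Then $\delta=H\cap\lambda$ is an ordinal below $\lambda$. Call a subset of $\delta$ \define{null} if it is disjoint from some $X\in H$ with $\delta\in X\subseteq\lambda$. Bounded subsets of $\delta$ are null. Countable unions of null sets are null, by the closure of $H$. By elementarity, $\delta$ itself is not null.

Let $E(q,k)$ be the set of pairs $(\alpha,\beta)$ such that some extension of $q$ forces $\dot g(\alpha)=\beta\wedge\dot c(\alpha)=k$. Put
\[Y(q,k)=\{\alpha<\delta:(\alpha,\delta)\in E(q,k)\}.\]
These sets shrink as $q$ is extended. If $q\leq q_0$ lies in $H$, then by freeness and elementarity $\bigcup_kY(q,k)$ contains a nonempty final segment of $\delta$, and so is not null.

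We claim that there are $q^*\leq q_0$ in $H$ and $k\in\omega$ such that $Y(q,k)$ is not null for any $q\leq q^*$ in $H$. Otherwise we could choose $q_0\geq q_1\geq\cdots$ in $H$ with each $Y(q_{k+1},k)$ null. This sequence lies in $H$, so it has a lower bound $q\in H$. Then $\bigcup_kY(q,k)$ would be null.

Fix such $q^*$ and $k$. Put $r_0=r_1=q^*$ and choose $\alpha_0\in Y(r_0,k)$. Suppose that we have $r_n,r_{n+1}\leq q^*$ in $H$ and $\alpha_n\in Y(r_n,k)$. The set
\[\{\beta<\lambda:\beta>\alpha_n\text{ and }(\alpha_n,\beta)\in E(r_n,k)\}\]
lies in $H$ and contains $\delta$. So it meets $Y(r_{n+1},k)$. Let $\alpha_{n+1}$ be in the intersection. By elementarity there is $r_{n+2}\leq r_n$ in $H$ that forces $\dot g(\alpha_n)=\alpha_{n+1}\wedge\dot c(\alpha_n)=k$. At the end, let $p_i$ be a lower bound of $r_i\geq r_{i+2}\geq\cdots$.
\end{proof}

The conditions $p_0$ and $p_1$ need not be compatible. We will bring the two halves of the path together by working over a model that already knows which countable monochromatic functions occur.

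\begin{proof}[Proof of Theorem~\ref{thm:indep}(2) and (3)]
In each case we define an extension $V[G]$ satisfying GCH and a family $\G$ on $Z=\omega_2^{V[G]}$. By Proposition~\ref{prop:obstruction}, it suffices to show that $\G$ is tangled and has the right size. Given colorings $(c_g)_{g\in\G}$ in $V[G]$, let $R$ be the set of pairs $(m,k)$ such that $m$ is a countable subfunction of some $g\in\G$ and $c_g$ has constant value $k$ on $\dom m$.

We will find an intermediate model $W\models\mathrm{ZFC}+\mathrm{CH}$ such that, for $\lambda=\omega_2^W$,
\begin{enumerate}
\item[(i)] $R_\lambda=\{(m,k)\in R:m\subseteq\lambda\times\lambda\}$ belongs to $W$, and
\item[(ii)] $V[G]$ is a generic extension of $W$ by a forcing $\Q$ that is $\sigma$-closed in $W$, and some member $g\colon\lambda\to\lambda$ of $\G$ has a free $\Q$-name $\dot g$.
\end{enumerate}
This is enough. Let $\dot c$ be a name for $c_g$. Some condition $q_0$ forces that $\dot c\colon\lambda\to\omega$, and that $(m,k)\in\check R_\lambda$ for every countable $m\subseteq\dot g$ on whose domain $\dot c$ has constant value $k$. Apply Lemma~\ref{lem:path} in $W$, and put
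\[m_i=\{(\alpha_n,\alpha_{n+1}):n\equiv i\ (\mathrm{mod}\ 2)\}\qquad(i<2).\]
Then $p_i$ forces $(\check m_i,k)\in\check R_\lambda$. This is a statement about sets in $W$, so $(m_0,k)$ and $(m_1,k)$ both belong to $R$. Two members of $\G$ witnessing this, together with the points $z_n=\alpha_n$, are as required in the definition of a tangled family.

For (2), assume GCH in $V$ and force with the partial functions from $\omega_3\times\omega_2$ to $\omega_2$ of size at most $\aleph_1$. This forcing adds no $\omega_1$-sequences, has the $\aleph_3$-chain condition, and preserves cardinals and GCH. Let $\G$ consist of all functions from $\omega_2$ to $\omega_2$ in $V[G]$, so $|\G|=\aleph_3$. The set $R$ is a subset of a ground model set of size $\aleph_2$. By the chain condition, it lies in $W=V[G\res(\zeta\times\omega_2)]$ for some $\zeta<\omega_3$. Let $\Q$ consist of the conditions with domain contained in $[\zeta,\omega_3)\times\omega_2$, and let $\dot g$ be the canonical name for $\alpha\mapsto(\bigcup G)(\zeta,\alpha)$. Then (i) and (ii) hold.

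For (3), assume that GCH holds in $V$ and that $\mu$ is Mahlo. Force with the L\'evy collapse $\mathrm{Col}(\omega_1,{<}\mu)$, whose conditions are the countable partial functions $p$ on $\mu\times\omega_1$ with $p(\xi,\eta)<\xi$. This forcing is $\sigma$-closed and has the $\mu$-chain condition. In $V[G]$ we have GCH and $\mu=\omega_2$. Let $\G$ consist of all functions $\xi\to\xi$ in $V[G]$, for $\xi<\mu$, so $|\G|=\aleph_2$.

Fix a name $\dot R$ for $R$. All countable subsets $m$ of $\mu\times\mu$ lie in $V$. In $V$, choose for each such $m$ and each $k$ a maximal antichain of conditions deciding whether $(m,k)\in\dot R$. Each of these antichains is contained in $\mathrm{Col}(\omega_1,{<}\zeta)$ for some $\zeta<\mu$. As $\mu$ is inaccessible, there is a club of $\lambda<\mu$ such that $\mathrm{Col}(\omega_1,{<}\lambda)$ contains the antichains for all $m$ bounded below $\lambda$. As $\mu$ is Mahlo, we can pick an inaccessible $\lambda$ in this club. Every countable subset of $\lambda\times\lambda$ is then bounded.

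Let $W=V[G\cap\mathrm{Col}(\omega_1,{<}\lambda)]$. Then $W\models\mathrm{CH}$, $\lambda=\omega_2^W$, and (i) holds by the choice of $\lambda$. Let $\Q$ consist of the conditions with domain contained in $[\lambda,\mu)\times\omega_1$. It is $\sigma$-closed in $W$. Let $\dot g$ be the canonical name for the function on $\lambda$ that sends $\alpha$ to $(\bigcup G)(\lambda+\alpha,0)$ if this value is below $\lambda$, and to $0$ otherwise. A condition mentions $\lambda+\alpha$ for only boundedly many $\alpha<\lambda$, so $\dot g$ is free. Its value lies in $\G$ because $\lambda<\mu$. This gives (ii) and completes the proof.
\end{proof}

\end{document}
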